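\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\title{Path continuity and maximal inequalities for stochastic\\ convolutions with general semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-30pt}

\begin{abstract}
The stochastic convolution of a contraction semigroup with an adapted, square integrable integrand has continuous paths. Here we settle the long-standing question of whether this is true for every strongly continuous semigroup on a Hilbert space. It is not: even for a compact analytic semigroup and a scalar Brownian motion, the convolution can be almost surely unbounded. We then identify the semigroups for which it is true. On any $2$-smooth Banach space, path continuity and the maximal inequality are each equivalent to the existence of an equivalent $2$-smooth norm in which the semigroup is quasi-contractive. For arbitrary semigroups on Hilbert spaces, we show that integrands with paths in $L^2\log^aL$ always give continuous convolutions if and only if $a\ge1$. We also show that no condition on the semigroup is needed when the driver has independent increments. In particular, every Ornstein--Uhlenbeck process driven by a L\'evy process in a Hilbert space has a c\`adl\`ag version in that space.
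\end{abstract}

\section{Introduction}

Two properties of the It\^o integral are used throughout stochastic analysis: it has continuous paths, and its running supremum is controlled by the $L^2$ norm of the integrand. For stochastic partial differential equations, the It\^o integral is replaced by a moving average. Indeed, if $A$ generates a $C_0$-semigroup $S$, then the mild solution of $\diff X_t=AX_t\diff t+g_t\diff W_t$ with $X_0=0$ is the \emph{stochastic convolution}
\begin{equation}\label{eq:conv}
(S\diamond g)_t\;:=\;\int_0^tS(t-s)g_s\diff W_s .
\end{equation}
This is defined at each fixed time as soon as $g$ is adapted with square integrable paths. In general it is not a semimartingale. It is therefore a basic question whether \eqref{eq:conv} has a continuous version, and whether
\begin{equation}\label{eq:MI}\tag{MI}
\E\Big[\sup_{t\in[0,1]\cap\Q}\|(S\diamond g)_t\|^p\Big]\;\le\;C\,\E\Big[\Big(\int_0^1\|g_s\|^2\diff s\Big)^{p/2}\Big]
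\end{equation}
with $C$ independent of $g$.

\subsection{Stochastic convolutions and the continuity problem}

For contraction semigroups on Hilbert spaces, positive answers go back to Kotelenez \cite{Kot}, Tubaro \cite{Tub} and Ichikawa \cite{Ich}. Hausenblas \& Seidler \cite{HS} gave a short proof by unitary dilation. Following Brze\'zniak \& Peszat \cite{BP}, van Neerven \& Zhu \cite{NZ} extended the result to contraction semigroups on all $2$-smooth Banach spaces, and van Neerven \& Veraar \cite{NV22} treated contractive evolution families. Veraar \& Weis \cite{VW} covered generators with a bounded $H^\infty$-calculus.

For a general semigroup, the main tool is the factorisation method of Da Prato, Kwapie\'n \& Zabczyk \cite{DKZ}. It requires the paths of $g$ to lie in $L^q$ for some $q>2$. Whether the natural exponent $q=2$ suffices for every $C_0$-semigroup has remained open, even on Hilbert spaces; see the survey \cite{NV20}. The known discontinuous examples are of a different kind, as they involve noise that does not live in the state space \cite{IMMTZ} or kernels outside the present setting \cite{BPZ}.

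\subsection{Main contributions}

Our results are as follows.
\begin{enumerate}[(1)]
\item Both questions have a negative answer on Hilbert spaces (Theorem \ref{thm:counter}).
\item The theorem of van Neerven \& Zhu has a converse. Up to renorming and an exponential factor, contractivity in a $2$-smooth norm is \emph{necessary} for path continuity and for \eqref{eq:MI} (Theorem \ref{thm:char}).
\item On Hilbert spaces, the $L^q$ condition of the factorisation method can be lowered to $L^2\log L$, and no smaller power of the logarithm works for all semigroups (Corollary \ref{cor:threshold}).
\item For drivers with independent increments, path regularity and a maximal inequality hold for every semigroup on a Hilbert space (Theorem \ref{thm:indep}).
\end{enumerate}
We know of no earlier proof of these statements, although we cannot exclude independent recent work, particularly on the more elementary items (1) and (4).

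A similar mechanism appears in S\o jmark \& Wunderlich \cite{SW}, who study weak convergence of stochastic integrals against heavy-tailed moving averages. They split a moving average into a well-behaved semimartingale and a remainder whose next movements can be read off from past innovations. An adapted integrand can use this knowledge to collect the variation of the remainder \cite[Sect.~3.3]{SW}. They prevent this either by a direct restriction on the integrand or by an independence assumption \cite[Sect.~4]{SW}.

In our problem the corresponding splitting is
\begin{equation}\label{eq:split}
(S\diamond g)_t\;=\;\int_0^tg_s\diff W_s\;+\;\int_0^t\big(S(t-s)-I\big)g_s\diff W_s .
\end{equation}
Here the integrand cannot act on the remainder by multiplication. It can, however, observe an innovation and then decide \emph{how long to wait} before producing the next one, much as in a coupled continuous-time random walk. This turns out to be enough to collect the variation of the remainder, and (2) is proved by showing that it is the only obstruction. Items (3) and (4) are the counterparts of the two remedies in \cite{SW}. No theorem of \cite{SW} is needed, and the ideas that we borrow are credited where they appear.

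\subsection{Overview of the paper}

Section \ref{sec:setting} fixes the setting. Section \ref{sec:counter} presents the counterexample, and Section \ref{sec:char} gives the characterisation. Section \ref{sec:beyond} contains the two positive results for arbitrary semigroups. The proofs are collected in Section \ref{sec:proofs}, and the Appendix states the three known estimates on which we rely.

\section{Semigroups, integrands, and their convolutions}\label{sec:setting}

All spaces are real and separable. A norm is \emph{$2$-smooth} if, for some $D\ge1$,
\[
\|x+y\|^2+\|x-y\|^2\;\le\;2\|x\|^2+2D^2\|y\|^2\qquad\text{for all }x,y.
\]
Examples are Hilbert norms and the norms of $L^q$ for $2\le q<\infty$. Throughout, $E$ is a Banach space with a $2$-smooth norm, and we write $H$ in place of $E$ when it is a Hilbert space. We work on the time interval $[0,1]$. For a $C_0$-semigroup $S$ on $E$ and a process $X$, we set
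\[
M:=\sup_{0\le t\le1}\|S(t)\|\ge1,\qquad |X|^*:=\sup_{t\in[0,1]\cap\Q}\|X_t\| .
\]
Up to null sets, $|X|^*$ is the same for all versions of $X$.

Let $W$ be a cylindrical Brownian motion on a Hilbert space $\mathcal K$, relative to a filtration $(\mathcal F_t)$ satisfying the usual conditions. An \emph{integrand} is a progressively measurable process $g$ with values in the $\gamma$-radonifying operators $\gamma(\mathcal K,E)$ whose \emph{energy} $\int_0^1\|g_s\|^2\diff s$ is almost surely finite. When $E=H$, these are the Hilbert--Schmidt operators. When $W$ is scalar, $g$ simply takes values in $E$. The stochastic integral is then well defined, with $\E\|\int g\diff W\|^2\le C\,\E\int\|g\|^2\diff s$; see \cite{NV20}.

We shall use that the integrals of two integrands agree almost surely on any event where the integrands agree. We also have
\begin{equation}\label{eq:flow}
(S\diamond g)_t\;=\;S(t-r)(S\diamond g)_r+\int_r^tS(t-s)g_s\diff W_s,\qquad r\le t.
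\end{equation}
If a random time $\tau$ takes finitely many values, then $X_\tau$ stands for $\sum_tX_t\ind_{\{\tau=t\}}$.

\section{Adapted integrands can make the convolution explode}\label{sec:counter}

For $a\ge0$, define
\[
\mathcal E_a(g)\;:=\;\int_0^1\|g_s\|^2\log^a\big(e+\|g_s\|\big)\diff s .
\]
This dominates the energy, which is $\mathcal E_0(g)$.

\begin{theorem}[An unbounded stochastic convolution]\label{thm:counter}
Let $0\le a<1$ and let $W$ be a scalar Brownian motion. There exist a compact, analytic, exponentially stable $C_0$-semigroup $S$ on a Hilbert space and an integrand $g$, adapted to the filtration of $W$, such that
\[
\mathcal E_a(g)\le1\qquad\text{and}\qquad|S\diamond g|^*=\infty\qquad\text{almost surely}.
\]
In particular, $S\diamond g$ has no continuous, weakly continuous or c\`adl\`ag version, and \eqref{eq:MI} fails for every $p>0$.
\end{theorem}

The semigroup is diagonal with respect to a conditional basis $(e_k)$. This is a classical source of counterexamples in operator theory \cite{BC}. The integrand delivers short impulses $c_k\gamma_ke_k$, with $\gamma_k$ standard Gaussian, to modes that decay faster and faster. If $\gamma_k\ge0$, it proceeds at once to the next impulse. If $\gamma_k<0$, it waits until the $k$-th mode has died out, which takes too little time to affect the earlier modes. Up to a bounded error, what is left after $n$ impulses is
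\[
\sum_{k\le n}c_k\gamma_k^+e_k\;=\;\sum_{k\le n}c_k\gamma_ke_k\;+\;\sum_{k\le n}c_k\gamma_k^-e_k ,
\]
which is the splitting \eqref{eq:split}. The martingale converges whenever $\sum c_k^2<\infty$. The remainder has nonnegative coefficients, and in a conditional basis it need not stay bounded.

\section{A characterisation of path continuity}\label{sec:char}

\subsection{The main result}

\begin{theorem}[Continuity is equivalent to a contractive renorming]\label{thm:char}
For a $C_0$-semigroup $S$ on a $2$-smooth Banach space $E$, the following are equivalent.
\begin{enumerate}[(a)]
\item There are $\omega\ge0$ and an equivalent $2$-smooth norm $|\cdot|$ on $E$ such that $|S(t)x|\le e^{\omega t}|x|$ for all $t\ge0$ and $x\in E$.
\item For every $W$ and every integrand $g$, the process $S\diamond g$ has a continuous version.
\item For every $p\in(0,\infty)$, the inequality \eqref{eq:MI} holds for all $W$ and $g$.
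\item For some $p\in(0,\infty)$, the inequality \eqref{eq:MI} holds for scalar $W$ and all $g$.
\item For scalar $W$, we have $\Pro(|S\diamond g|^*<\infty)>0$ whenever $g$ is adapted to the filtration of $W$ and has energy at most one.
\end{enumerate}
\end{theorem}

Thus there is a dichotomy. Either all convolutions with $S$ are continuous and obey all the inequalities \eqref{eq:MI}, or some integrand of bounded energy produces almost surely unbounded paths.

\begin{remark}
When $E$ is a Hilbert space, we do not assert that the norm in (a) can be chosen to come from an inner product. We do not know whether this is always possible.
\end{remark}

\subsection{Random walks with adapted waiting times}

The new implication in Theorem \ref{thm:char} is (e)$\Rightarrow$(a). It rests on a discrete model of the strategy in Section \ref{sec:counter}.

\begin{defi}[Schedules]\label{def:schedule}
Let $N\ge0$ and let $\eps_1,\dots,\eps_N$ be independent uniform signs. A \emph{schedule} consists of times $0\le t_1\le\dots\le t_{N+1}$ and vectors $y_1,\dots,y_N\in E$, where $t_k$ and $y_k$ are functions of $\eps_1,\dots,\eps_{k-1}$. Its \emph{states} and its \emph{cost} are
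\[
Z_n:=\sum_{k=1}^n\eps_kS(t_{n+1}-t_k)y_k\quad(0\le n\le N),\qquad V:=\sum_{k=1}^N\|y_k\|^2 .
\]
It has \emph{horizon} $\delta$ if $t_{N+1}\le\delta$ for all values of the signs.
\end{defi}

Note that the waiting time $t_{k+1}-t_k$ may depend on $\eps_k$. Our first step adapts Pisier's construction of smooth norms from martingale inequalities \cite{Pis}. Since schedules are allowed to wait, the resulting norm makes the semigroup quasi-contractive.

\begin{prop}[From schedules to a norm]\label{prop:norm}
Suppose there are $\delta\in(0,1]$ and $C<\infty$ such that $\E\|Z_N\|^2\le C\,\E V$ for all schedules with horizon $\delta$. Then condition (a) holds.
\end{prop}

The second step is a good-$\lambda$ argument in the manner of Burkholder \cite{Bur}.

\begin{prop}[From probabilities to moments]\label{prop:goodlambda}
Let $\delta\in(0,1]$, $K\ge1$ and $\eta:=1/(18M^2)$. Suppose that $\Pro(\|Z_N\|>K)\le\eta$ for all schedules with horizon $\delta$ and $V\le1$. Then $\E\|Z_N\|^2\le18M^2K^2\,\E V$ for all schedules with horizon $\delta$.
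\end{prop}

Finally, a Brownian motion can imitate any schedule.

\begin{prop}[From schedules to integrands]\label{prop:realise}
There is an absolute constant $c_0>0$ with the following property. Let $W$ be scalar, let $K>0$, and take a schedule with horizon $\delta\in(0,1/2]$ and $V\le1$. Then there is an integrand $f$ of energy at most one, adapted to the filtration of $W$ and vanishing after time $2\delta$, such that
\[
\Pro\Big(\sup_{t\in[0,2\delta]\cap\Q}\|(S\diamond f)_t\|>K/2\Big)\;\ge\;c_0\,\Pro(\|Z_N\|>K).
\]
\end{prop}

\section{Going beyond contractive renormings}\label{sec:beyond}

In this section, $S$ is an arbitrary $C_0$-semigroup on a Hilbert space $H$. By Theorem \ref{thm:counter}, any positive result must now restrict the driver.

\subsection{Direct control of the integrand}\label{sec:direct}

For an integrand of energy at most one, Gaussian tail bounds show that the maximum of $\|S\diamond g\|$ over $n$ fixed times is at most of order $(\log n)^{1/2}$. For general families of stochastic integrals this order is sharp; see \cite{NV22,CvW} for such estimates and their use in numerical analysis. The semigroup law always improves the exponent. Set
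\begin{equation}\label{eq:theta}
\rho:=\Big(1-\frac1{16M^2}\Big)^{1/2},\qquad\theta:=\log_2(1+\rho)\in(0,1).
\end{equation}

\begin{prop}[Maxima over finitely many times]\label{prop:grid}
If $g$ has energy at most one and $G\subset[0,1]$ is a deterministic set of $n\ge3$ points, then
\[
\E\Big[\max_{t\in G}\|(S\diamond g)_t\|\Big]\;\le\;10\,M\,(\log n)^{\theta/2}.
\]
\end{prop}

The proof cuts the integrand into about $\log n$ pieces of equal energy and evaluates their contributions at a stopping time. An information bound of the type used by Russo \& Zou \cite{RZ} controls the sizes of these contributions. The semigroup law then shows that, after a small modification, they form a basic sequence. As in the theorems of Gurari\u{\i} \& Gurari\u{\i} \cite{GG} and James \cite{Jam}, this gains a power over the triangle inequality.

\begin{theorem}[Continuity under a logarithmic condition]\label{thm:log}
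If $a>\theta$ and $\mathcal E_a(g)<\infty$ almost surely, then $S\diamond g$ has a continuous version.
\end{theorem}

Since $\theta<1$, Theorems \ref{thm:counter} and \ref{thm:log} give the exact threshold, endpoint included.

\begin{cor}[The critical power of the logarithm]\label{cor:threshold}
Let $a\ge0$. The condition $\mathcal E_a(g)<\infty$ a.s.\ guarantees a continuous version of $S\diamond g$ for every $C_0$-semigroup on every Hilbert space if and only if $a\ge1$.
\end{cor}

\subsection{Drivers with independent increments}\label{sec:indep}

The integrand of Section \ref{sec:counter} has to react to the noise. If such reactions are ruled out, then no logarithm is lost, and jumps may be allowed as well.

\begin{theorem}[Independent increments]\label{thm:indep}
Let $L$ be a square integrable c\`adl\`ag martingale in $H$ with independent increments and $L_0=0$. Then $X_t:=\int_{(0,t]}S(t-s)\diff L_s$ satisfies
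\[
\E\big[(|X|^*)^2\big]^{1/2}\;\le\;18\,M^3\,\E\big[\|L_1\|^2\big]^{1/2}.
\]
Moreover, $X$ has a c\`adl\`ag version, which is continuous if $L$ is.
\end{theorem}

This covers $S\diamond g$ for every deterministic $g$ of finite energy. The proof combines symmetrisation with the bisection method for maximal moment inequalities, as in M\'oricz \cite{Mor}.

A L\'evy process in $H$ is the sum of a martingale as in Theorem \ref{thm:indep}, a linear drift and a compound Poisson process. The last two have c\`adl\`ag convolutions, path by path. We thus obtain the following result, which is classical for quasi-contractive semigroups \cite[Ch.~9]{PZ}.

\begin{cor}[Ornstein--Uhlenbeck processes]
For every $C_0$-semigroup $S$ on $H$ and every L\'evy process $L$ in $H$, the process $t\mapsto\int_{(0,t]}S(t-s)\diff L_s$ has a c\`adl\`ag version in $H$.
\end{cor}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs pertaining to Section \ref{sec:counter}}

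\begin{proof}[Proof of Theorem \ref{thm:counter}]
Choose $\beta$ and $b$ with $1+a<2b<1+\beta<2$.

\emph{The semigroup.} Let $H:=L^2((0,\pi),x^{-\beta}\diff x)$ and $e_k(x):=\cos kx$ for $k\ge0$. By Babenko's theorem \cite{Bab}, the symmetric partial sums of Fourier series converge in $L^2((-\pi,\pi),|x|^{-\beta}\diff x)$ when $|\beta|<1$. Restricting to even functions, $(e_k)$ is a Schauder basis of $H$. Let $P_k$ be the basis projection onto the span of $e_0,\dots,e_k$, so that $B:=\sup_k\|P_k\|<\infty$. Clearly $\|e_k\|\le\|e_0\|$. Since $\cos kx\ge1/2$ for $k\le n$ and $0<x<1/n$, we have
\begin{equation}\label{eq:positive}
\Big\|\sum_{k=1}^n\alpha_ke_k\Big\|\;\ge\;\frac12\,n^{(\beta-1)/2}\sum_{k=1}^n\alpha_k\qquad\text{whenever }\alpha_1,\dots,\alpha_n\ge0 .
\end{equation}
Put $u_j:=(j!)^{-2}$ and
\[
d_k:=u_{3k},\qquad\lambda_k:=1/u_{3k+1},\qquad h_k:=u_{3k+2}.
\]
Define $S(0):=I$ and, for $t>0$,
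\[
S(t):=\sum_{k\ge0}\big(e^{-\lambda_kt}-e^{-\lambda_{k+1}t}\big)P_k .
\]
The series converges in norm, so $S(t)$ is compact and $\|S(t)\|\le Be^{-t}$. As $S(t)e_k=e^{-\lambda_kt}e_k$, density shows that $S$ is a $C_0$-semigroup. For $\operatorname{Re}z>0$ we have $\sum_k|e^{-\lambda_kz}-e^{-\lambda_{k+1}z}|\le|z|/\operatorname{Re}z$. Hence the same series gives an analytic extension on the complexification of $H$, bounded on each sector of angle less than $\pi/2$.

\emph{The integrand.} Starting from $t_1:=0$, define recursively
\[
\gamma_k:=h_k^{-1/2}\big(W_{t_k+h_k}-W_{t_k}\big),\qquad t_{k+1}:=t_k+h_k+d_k\ind_{\{\gamma_k<0\}} .
\]
Each $t_k$ is a stopping time with finitely many rational values, and $t_k\le\sum_{j\ge3}u_j<1$. By the strong Markov property, the $\gamma_k$ are independent standard Gaussians. Let
\[
g_s:=\sum_{k\ge1}k^{-b}h_k^{-1/2}\,e_k\,\ind_{(t_k,t_k+h_k]}(s).
\]
This process is predictable. Since $\log(1/h_k)\le Ck\log(k+1)$ and $2b>1+a$, we have the deterministic bound
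\[
\mathcal E_a(g)\;\le\;C\sum_{k\ge1}k^{-2b}\big(k\log(k+1)\big)^a\;<\;\infty .
\]

\emph{The explosion.} With $X:=S\diamond g$, we have
\[
X_{t_{n+1}}=\sum_{k=1}^nk^{-b}q_{k,n}\tilde\gamma_k\,e_k,
\]
where
\[
q_{k,n}:=e^{-\lambda_k(t_{n+1}-t_k-h_k)},\qquad\tilde\gamma_k:=h_k^{-1/2}\int_{t_k}^{t_k+h_k}e^{-\lambda_k(t_k+h_k-s)}\diff W_s .
\]
The It\^o isometry gives $\E|\tilde\gamma_k-\gamma_k|\le\lambda_kh_k\le k^{-2}$. If $\gamma_k<0$, then $q_{k,n}\le e^{-\lambda_kd_k}=e^{-(3k+1)^2}\le k^{-2}$. If $\gamma_k\ge0$, then
\[
1-q_{k,n}\;\le\;\lambda_k\sum_{l>k}(d_l+h_l)\;\le\;2u_{3k+3}/u_{3k+1}\;\le\;k^{-2}.
\]
Consequently,
\[
\sup_{n\ge1}\Big\|X_{t_{n+1}}-\sum_{k=1}^nk^{-b}\gamma_k^+e_k\Big\|\;\le\;\|e_0\|\sum_{k\ge1}\big(|\tilde\gamma_k-\gamma_k|+k^{-2}|\gamma_k|\big),
\]
and the right-hand side has finite expectation. On the other hand, \eqref{eq:positive} yields
\[
\Big\|\sum_{k=1}^nk^{-b}\gamma_k^+e_k\Big\|\;\ge\;\frac12\,n^{(1+\beta)/2-b}\cdot\frac1n\sum_{k=1}^n\gamma_k^+ ,
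\]
which tends to infinity almost surely by the law of large numbers. As the $t_n$ are rational, $|X|^*=\infty$ almost surely. Multiplying $g$ by a small constant ensures $\mathcal E_a(g)\le1$.
\end{proof}

\subsection{Proofs pertaining to Section \ref{sec:char}}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
Choose $\omega\ge0$ and $M_0\ge1$ such that $T(t):=e^{-\omega t}S(t)$ satisfies $\|T(t)\|\le M_0e^{-t}$ for all $t\ge0$. For a schedule with arbitrary horizon, set
\[
Z^T:=\sum_{k=1}^N\eps_kT(t_{N+1}-t_k)y_k .
\]
We first show that there is a constant $C_1$, independent of the schedule, with
\begin{equation}\label{eq:global}
\E\|Z^T\|^2\;\le\;C_1\,\E V .
\end{equation}
For each integer $j\ge0$, the times and vectors
\[
t^j_k:=(t_k-j\delta)^+\wedge\delta,\qquad y^j_k:=e^{\omega t^j_k}\,y_k\,\ind_{\{j\delta\le t_k<(j+1)\delta\}}
\]
form a schedule with horizon $\delta$. Denote its final state by $Z^j$ and its cost by $V^j$, and note that $\sum_jV^j\le e^{2\omega\delta}V$. Put $r_j:=(t_{N+1}-(j+1)\delta)^+$. If $j\delta\le t_k<(j+1)\delta$, then $t_{N+1}-t_k=r_j+t^j_{N+1}-t^j_k$. Therefore
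\[
Z^T=\sum_{j:\,j\delta\le t_{N+1}}e^{-\omega t^j_{N+1}}\,T(r_j)Z^j .
\]
Over this range of $j$, we have $\sum_je^{-2r_j}\le c_\delta:=1+(1-e^{-2\delta})^{-1}$. By Cauchy--Schwarz, $\|Z^T\|^2\le M_0^2c_\delta\sum_j\|Z^j\|^2$, so the hypothesis gives \eqref{eq:global}.

Now define
\[
U(x):=\sup\;\E\Big[\,\|T(t_{N+1})x+Z^T\|^2-2C_1V\,\Big],
\]
where the supremum runs over all schedules. The schedule with $N=0$ and $t_1=0$, together with \eqref{eq:global}, shows that
\[
\|x\|^2\;\le\;U(x)\;\le\;2M_0^2\|x\|^2 .
\]
As a supremum of convex functions, $U$ is convex. Replacing each $y_k$ by $\lambda y_k$ shows that $U(\lambda x)=\lambda^2U(x)$ for real $\lambda\ne0$. Hence $|x|:=U(x)^{1/2}$ is the Minkowski functional of the symmetric convex set $\{U\le1\}$, and it is an equivalent norm.

Adding $t$ to all the times of a schedule leaves $Z^T$ and $V$ unchanged and replaces $T(t_{N+1})x$ by $T(t_{N+1})T(t)x$. Thus $U(T(t)x)\le U(x)$, that is, $|S(t)x|\le e^{\omega t}|x|$.

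Finally, fix $x,y\in E$ and take one schedule for $x+y$ and one for $x-y$. By appending zero vectors with zero waiting times, we may assume that they have the same length. Form a new schedule which starts with $t_1=0$ and $y_1=y$, and then uses the remaining signs to follow the schedule for $x+\eps_1y$. Its value at $x$ is the average of the two given values minus $2C_1\|y\|^2$. Taking suprema, we obtain
\[
U(x+y)+U(x-y)\;\le\;2U(x)+4C_1\|y\|^2\;\le\;2U(x)+4C_1U(y),
\]
so $|\cdot|$ is $2$-smooth.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:goodlambda}]
Write $Z^*:=\max_{n\le N}\|Z_n\|$, and note that $Z_n$ is a function of $\eps_1,\dots,\eps_n$. If $\kappa\le N$ is a stopping time for the signs, then $t_{k\wedge(\kappa+1)}$ and $y_k\ind_{\{k\le\kappa\}}$ form a schedule with final state $Z_\kappa$. Stopping when $\|Z_n\|$ first exceeds $K$, we can therefore strengthen the hypothesis to
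\begin{equation}\label{eq:weakmax}
\Pro(Z^*>K)\le\eta\qquad\text{for all schedules with horizon $\delta$ and $V\le1$}.
\end{equation}

Take any schedule with horizon $\delta$ and let $\lambda>0$. Let $\nu\ge1$ be the first $n$ with $\|Z_n\|>\lambda$, where $\nu=\infty$ if there is none. Consider the schedule with the same times and the vectors
\[
y_k':=y_k\,\ind_{\{k>\nu\}}\,\ind_{\{\|y_1\|^2+\dots+\|y_k\|^2\le\lambda^2/K^2\}},
\]
and denote its states by $Z'_n$. Fix values of $\eps_1,\dots,\eps_n$ for which $\nu=n$. Then $(t_k,Ky'_k/\lambda)_{k>n}$ is a schedule in the remaining signs, with horizon $\delta$ and cost at most one. Applying \eqref{eq:weakmax} and summing over these values and over $n$, we get
\[
\Pro\Big(\max_m\|Z'_m\|>\lambda\Big)\;\le\;\eta\,\Pro(Z^*>\lambda).
\]
On the event $\{V\le\lambda^2/K^2\}$, we have for $m\ge\nu$ that
\[
Z_m=S(t_{m+1}-t_\nu)\big(Z_{\nu-1}+\eps_\nu y_\nu\big)+Z'_m,
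\]
and the first term has norm at most $2M\lambda$. It follows that
\[
\Pro(Z^*>3M\lambda)\;\le\;\eta\,\Pro(Z^*>\lambda)+\Pro(K^2V>\lambda^2).
\]
Integrating against $2\lambda\diff\lambda$ gives $(9M^2)^{-1}\E[(Z^*)^2]\le\eta\,\E[(Z^*)^2]+K^2\,\E V$. All terms are finite, so the claim follows from the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:realise}]
We may assume that $\pi_0:=\Pro(\|Z_N\|>K)>0$. Replace each $t_k$ by $\lfloor qt_k\rfloor/q$ for a large integer $q$. This gives a schedule with rational times. There are finitely many sign patterns, so strong continuity ensures that still $\Pro(\|Z_N\|>K)\ge\pi_0$.

Let $h>0$ be rational with $Nh\le\delta$. We generate the signs from $W$ by the recursion
\[
s_k:=t_k+(k-1)h,\qquad\gamma_k:=h^{-1/2}\big(W_{s_k+h}-W_{s_k}\big),\qquad\eps_k:=\operatorname{sgn}\gamma_k .
\]
Since $s_{k+1}\ge s_k+h$ and $s_{k+1}$ is known at time $s_k+h$, the $s_k$ are stopping times and the $\gamma_k$ are independent standard Gaussians. Put
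\[
f:=\sum_{k=1}^Nh^{-1/2}y_k\ind_{(s_k,s_k+h]},\qquad\tau:=s_{N+1}\le2\delta,\qquad Y:=\sum_{k=1}^N\gamma_kS(t_{N+1}-t_k)y_k .
\]
The energy of $f$ is $V\le1$, and $\tau$ takes finitely many rational values. On the event that the signs form a given pattern, $(S\diamond f)_\tau-Y$ equals
\[
\sum_{k=1}^Nh^{-1/2}\int_{s_k}^{s_k+h}\big(S(\tau-s)-S(t_{N+1}-t_k)\big)y_k\diff W_s,
\]
with all times and vectors frozen at their values for that pattern. The two arguments of $S$ differ by at most $Nh$, so this tends to zero in $L^2$ as $h\to0$. Hence $(S\diamond f)_\tau-Y\to0$ in probability.

Now condition on the signs. The $|\gamma_k|$ remain independent, with mean $\mu=(2/\pi)^{1/2}>3/4$. If $x^*$ is a norming functional for $Z_N$, then
\[
\|Y\|\;\ge\;x^*(Y)\;=\;\mu\|Z_N\|+\Xi,\qquad\Xi=\sum_{k=1}^N\alpha_k\big(|\gamma_k|-\mu\big),
\]
for real numbers $\alpha_k$ determined by the signs. We have $\E\Xi^4\le\kappa_0(\E\Xi^2)^2$ for an absolute constant $\kappa_0\ge1$. Since $\Xi$ is centred, H\"older's inequality gives
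\[
\kappa_0^{-1/2}(\E\Xi^2)^{1/2}\;\le\;\E|\Xi|\;=\;2\,\E\Xi^+\;\le\;2\,(\E\Xi^2)^{1/2}\,\Pro(\Xi\ge0)^{1/2}.
\]
Thus $\Pro(\Xi\ge0)\ge1/(4\kappa_0)$, which also holds if $\Xi=0$. Removing the conditioning, $\Pro(\|Y\|>3K/4)\ge\pi_0/(4\kappa_0)$ for every $h$. For small $h$, the claim follows with $c_0:=1/(8\kappa_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Assume (a). The convolution of the semigroup $e^{-\omega t}S(t)$ with the integrand $e^{-\omega s}g_s$ is $e^{-\omega t}(S\diamond g)_t$. Hence Theorem \ref{thm:NZ}, applied in $(E,|\cdot|)$, gives (b) and (c). The implications (b)$\Rightarrow$(e) and (c)$\Rightarrow$(d)$\Rightarrow$(e) are immediate.

It remains to show that (e) fails if (a) fails. For $n\ge1$, set
\[
r_n:=1-2^{1-n},\qquad\delta_n:=2^{-n-1},\qquad K_n:=n2^{n+1}.
\]
By Propositions \ref{prop:norm} and \ref{prop:goodlambda}, there is a schedule with horizon $\delta_n$, cost at most one and $\Pro(\|Z_N\|>K_n)>\eta$. Let $f^n$ be the integrand given by Proposition \ref{prop:realise} for this schedule and the Brownian motion $W_{r_n+\bullet}-W_{r_n}$. Since $r_{n+1}-r_n=2\delta_n$, we can define
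\[
g_s:=\sum_{n\ge1}2^{-n}f^n_{s-r_n}\ind_{(r_n,r_{n+1}]}(s),
\]
which has energy at most one. The events
\[
A_n:=\Big\{\,\Big\|\int_{r_n}^tS(t-s)g_s\diff W_s\Big\|>n\ \text{ for some }t\in[r_n,r_{n+1}]\cap\Q\,\Big\}
\]
depend on increments of $W$ over disjoint intervals, and $\Pro(A_n)\ge c_0\eta$. By the second Borel--Cantelli lemma, infinitely many of them occur almost surely. On $A_n$, \eqref{eq:flow} gives $(1+M)|S\diamond g|^*>n$. Hence $|S\diamond g|^*=\infty$ almost surely.
\end{proof}

\subsection{Proofs pertaining to Section \ref{sec:direct}}

\begin{proof}[Proof of Proposition \ref{prop:grid}]
Let $X:=S\diamond g$ and choose $J=2^m$ with $\log n\le J<2\log n$. We shall prove that
\begin{equation}\label{eq:stopped}
\E\|X_\tau\|^2\;\le\;10M^2J^\theta\qquad\text{for every $G$-valued stopping time }\tau .
\end{equation}
This suffices. Indeed, let $\tau$ be the first $t\in G$ with $\|X_t\|>\lambda$, or $\max G$ if there is none. Then \eqref{eq:stopped} gives $\Pro(\max_G\|X_t\|>\lambda)\le10M^2J^\theta\lambda^{-2}$. Integrating, $\E\max_G\|X_t\|\le2\sqrt{10}\,MJ^{\theta/2}\le10M(\log n)^{\theta/2}$.

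Fix $\tau$. Replacing $g$ by $g\ind_{[0,\tau]}$ does not change $X_\tau$, so we assume that $g$ vanishes after $\tau$. Define $\sigma_J:=1$ and
\[
\sigma_k:=\inf\Big\{t\in[0,1]:\int_0^t\|g_s\|^2\diff s\ge k/J\Big\}\wedge1,\qquad0\le k<J.
\]
The energy of $g$ on each $(\sigma_{k-1},\sigma_k]$ is at most $1/J$. Let $\G_k:=\mathcal F_{\sigma_k}$ and, for $t\in G$, put
\[
w_k(t):=\int_{\sigma_{k-1}}^{\sigma_k}\ind_{\{s\le t\}}S(t-s)g_s\diff W_s,\qquad p_k(t):=\Pro(\tau=t\mid\G_k).
\]
Then $w_k(t)$ is $\G_k$-measurable, and $X_\tau=\sum_{k=1}^Jv_k$ with $v_k:=w_k(\tau)$. Since $g$ vanishes after $\tau$, the semigroup law gives
\begin{equation}\label{eq:after}
w_k(t)=S(t-\tau)v_k\qquad\text{on }\{\tau\le t\}.
\end{equation}

\emph{Step 1: the sizes of the $v_k$.} Let $F_k(t):=\exp(J\|w_k(t)\|^2/(4M^2))$. By Proposition \ref{prop:tail}, $\E[F_k(t)\mid\G_{k-1}]\le3$. As $p_k(\tau)>0$ almost surely, conditioning first on $\G_k$ and then on $\G_{k-1}$ yields
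\[
\E\Big[F_k(\tau)\,\frac{p_{k-1}(\tau)}{p_k(\tau)}\Big]\;\le\;\sum_{t\in G}\E\big[F_k(t)\,p_{k-1}(t)\big]\;\le\;3 .
\]
The conditional entropies $I_k:=-\E\log p_k(\tau)$ lie in $[0,\log n]$. By Jensen's inequality,
\[
\frac{J}{4M^2}\,\E\|v_k\|^2\;\le\;\log3+I_{k-1}-I_k .
\]
Summing over $k$ and using $\log n\le J$, we obtain
\begin{equation}\label{eq:sizes}
\sum_{k=1}^J\E\|v_k\|^2\;\le\;4M^2(\log3+1)\;\le\;9M^2 .
\end{equation}

\emph{Step 2: later pieces cannot cancel earlier ones.} Fix $1\le l<J$ and $c\in\R^J$, with Euclidean norm $|c|$. Set
\[
R(t):=\sum_{k\le l}c_kw_k(t),\qquad R'(t):=\sum_{k>l}c_kw_k(t),\qquad Y:=\sum_{k=1}^Jc_kv_k .
\]
The variable $R'(t)$ is a stochastic integral over $(\sigma_l,1]$ whose integrand has energy at most $M^2|c|^2/J$. By Proposition \ref{prop:tail},
\[
\E\big[\|R'(t)\|^4\mid\G_l\big]^{1/4}\;\le\;2M|c|J^{-1/2}.
\]
Abbreviate
\[
p(t):=p_l(t),\qquad P(t):=\sum_{s\le t}p(s),\qquad y(t):=\frac{\E[\|Y\|\ind_{\{\tau=t\}}\mid\G_l]}{p(t)},
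\]
where sums run over $G$ and terms with $p(t)=0$ are omitted. By \eqref{eq:after}, we have $\|R(t)\|\le M\|Y\|+\|R'(t)\|$ on $\{\tau\le t\}$. Multiply by the indicator of this event and condition on $\G_l$. Since $R(t)$ is $\G_l$-measurable, H\"older's inequality gives, whenever $P(t)>0$,
\begin{equation}\label{eq:pointwise}
\|R(t)\|\;\le\;\frac M{P(t)}\sum_{s\le t}p(s)y(s)\;+\;2M|c|J^{-1/2}P(t)^{-1/4}.
\end{equation}
We now use the weighted Hardy inequality, which is Doob's $L^2$ inequality on $(G,p)$ for the filtration that separates the points of $G$ one at a time from the right. Together with Jensen's inequality, it gives
\[
\sum_tp(t)\Big(\frac1{P(t)}\sum_{s\le t}p(s)y(s)\Big)^2\;\le\;4\sum_tp(t)y(t)^2\;\le\;4\,\E\big[\|Y\|^2\mid\G_l\big].
\]
Moreover, $\sum_tp(t)P(t)^{-1/2}\le\int_0^1u^{-1/2}\diff u=2$. Since $\E\|R(\tau)\|^2=\E\sum_tp(t)\|R(t)\|^2$, it follows from \eqref{eq:pointwise} and Minkowski's inequality that
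\begin{equation}\label{eq:basic}
\Big\|\sum_{k\le l}c_kv_k\Big\|_{L^2(\Omega;H)}\;\le\;2M\,\Big\|\sum_{k\le J}c_kv_k\Big\|_{L^2(\Omega;H)}+2\sqrt2\,M|c|J^{-1/2}.
\end{equation}

\emph{Step 3: the gain of a power.} Let $\mathbf e_1,\dots,\mathbf e_J$ be the standard basis of $\R^J$, and consider the vectors $z_k:=(v_k,J^{-1/2}\mathbf e_k)$ in the Hilbert space $L^2(\Omega;H)\oplus\R^J$. By \eqref{eq:basic} and Cauchy--Schwarz,
\[
\Big\|\sum_{k\le l}c_kz_k\Big\|^2\;\le\;(12M^2+1)\Big\|\sum_{k\le J}c_kz_k\Big\|^2\;\le\;16M^2\Big\|\sum_{k\le J}c_kz_k\Big\|^2 .
\]
Let $z$ lie in the span of $z_1,\dots,z_l$ and $z'$ in the span of $z_{l+1},\dots,z_J$. Then $\|z\|^2\le16M^2\|z+\lambda z'\|^2$ for all $\lambda\in\R$. Minimising over $\lambda$ gives $|\langle z,z'\rangle|\le\rho\|z\|\|z'\|$, with $\rho$ as in \eqref{eq:theta}. Hence
\[
\|z+z'\|^2\;\le\;(1+\rho)\big(\|z\|^2+\|z'\|^2\big).
\]
Bisecting $\{1,\dots,J\}$ a total of $m$ times and using \eqref{eq:sizes}, we conclude that
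\[
\E\|X_\tau\|^2\;\le\;\Big\|\sum_{k=1}^Jz_k\Big\|^2\;\le\;(1+\rho)^m\sum_{k=1}^J\|z_k\|^2\;\le\;J^\theta(9M^2+1).
\]
This proves \eqref{eq:stopped}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
By stopping $g$ when the running integral in $\mathcal E_a(g)$ reaches a level $R$, and then letting $R\to\infty$, we may assume that $\mathcal E_a(g)\le R$ for a constant $R$. Below, $C$ may depend on $M$, $R$ and $a$. Put $b_m:=\exp(2^m)$ and write $g=\sum_{m\ge0}g^m$, where
\[
g^0:=g\ind_{\{\|g\|\le b_0\}},\qquad g^m:=g\ind_{\{b_{m-1}<\|g\|\le b_m\}}\quad(m\ge1).
\]
By Proposition \ref{prop:fact}, each $S\diamond g^m$ has a continuous version $X^m$. For $m\ge1$, the energy of $g^m$ is at most $R\,2^{-a(m-1)}$. Let $n:=\lceil b_m^8\rceil$, so that $\log n\le9\cdot2^m$. By \eqref{eq:flow},
\[
\sup_{t\le1}\|X^m_t\|\;\le\;M\max_{0\le i<n}\|X^m_{i/n}\|+\max_{0\le i<n}\;\sup_{i/n\le t\le(i+1)/n}\Big\|\int_{i/n}^tS(t-s)g^m_s\diff W_s\Big\| .
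\]
We estimate the first term by Proposition \ref{prop:grid}. For the second, we bound the fourth power of the maximum by the sum of the fourth powers and apply Proposition \ref{prop:fact}. This gives
\[
\E\Big[\sup_{t\le1}\|X^m_t\|\Big]\;\le\;C\,2^{-(a-\theta)m/2}+C\big(n\cdot b_m^4n^{-2}\big)^{1/4}\;\le\;C\,2^{-(a-\theta)m/2}+C\,b_m^{-1}.
\]
The right-hand side is summable, so $\sum_mX^m$ converges uniformly almost surely. For each fixed $t$, the series converges in $L^2$ to $(S\diamond g)_t$. Its sum is therefore a continuous version of $S\diamond g$.
\end{proof}

\subsection{Proofs pertaining to Section \ref{sec:indep}}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
For deterministic times $t_1<\dots<t_n$ in $(0,1]$, consider the seminorm
\[
\Phi(y_1,\dots,y_n):=\max_{j\le n}\Big\|\sum_{k\le j}S(t_j-t_k)y_k\Big\|
\]
on $H^n$. We claim that, for deterministic $y_k$ with $V:=\sum_k\|y_k\|^2$ and independent uniform signs $\eps_k$,
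\begin{equation}\label{eq:bisect}
\big\|\Phi(\eps_1y_1,\dots,\eps_ny_n)\big\|_{L^4}\;\le\;9M^2V^{1/2}.
\end{equation}
We argue by induction on $n$, the case $n=0$ being trivial. Let $m$ be the first index with $\sum_{k\le m}\|y_k\|^2\ge V/2$. The indices $k<m$ and the indices $k>m$ each contribute at most $V/2$ to $V$. Let $\Phi'$ and $\Phi''$ be the random variables defined like the one in \eqref{eq:bisect} from these two sets of indices. By the semigroup law,
\[
\Phi(\eps_1y_1,\dots,\eps_ny_n)\;\le\;\max\{\Phi',\Phi''\}+M\,\Big\|\sum_{k\le m}\eps_kS(t_m-t_k)y_k\Big\| .
\]
By the induction hypothesis, the first term has fourth moment at most $2(9M^2)^4(V/2)^2$. In a Hilbert space we have $\E\|\sum\eps_kx_k\|^4\le3(\sum\|x_k\|^2)^2$, so the second term has $L^4$ norm at most $3^{1/4}M^2V^{1/2}$. As $9\cdot2^{-1/4}+3^{1/4}<9$, this proves \eqref{eq:bisect}.

Now set $t_0:=0$ and $\xi_k:=\int_{(t_{k-1},t_k]}S(t_k-s)\diff L_s$. These variables are independent and centred, with $\sum_k\E\|\xi_k\|^2\le M^2\,\E\|L_1\|^2$. Moreover, $\max_j\|X_{t_j}\|=\Phi(\xi_1,\dots,\xi_n)$. Take the signs independent of $L$. Symmetrisation, followed by \eqref{eq:bisect} conditionally on the $\xi_k$, gives
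\[
\big\|\Phi(\xi_1,\dots,\xi_n)\big\|_{L^2}\;\le\;2\,\big\|\Phi(\eps_1\xi_1,\dots,\eps_n\xi_n)\big\|_{L^2}\;\le\;18M^3\,\E\big[\|L_1\|^2\big]^{1/2}.
\]
The maximal inequality follows by monotone convergence.

For the path regularity, let $A$ be the generator of $S$ and put $L^\lambda:=\lambda(\lambda-A)^{-1}L$ for large $\lambda$. This is a square integrable c\`adl\`ag martingale in the domain of $A$. By integration by parts, its convolution with $S$ has the version
\[
X^\lambda_t\;=\;L^\lambda_t+\int_0^tS(t-s)AL^\lambda_s\diff s ,
\]
which is c\`adl\`ag, and continuous if $L$ is. Each difference $L^\lambda-L^{\lambda'}$ has independent increments, and $L^\lambda_1\to L_1$ in $L^2$ as $\lambda\to\infty$. By the maximal inequality, $X^\lambda$ converges uniformly on $[0,1]$ almost surely along a subsequence. Since $X^\lambda_t\to X_t$ in $L^2$ for each $t$, the limit is the required version of $X$.
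\end{proof}

\appendix
\section{Known estimates for stochastic integrals and convolutions}

We state here the three results quoted in the proofs.

\begin{theorem}[Contraction semigroups, \cite{NZ}; see also \cite{NV22}]\label{thm:NZ}
Let $S$ be a $C_0$-semigroup of contractions on a Banach space with a $2$-smooth norm. Then $S\diamond g$ has a continuous version for every integrand $g$, and \eqref{eq:MI} holds for every $p\in(0,\infty)$.
\end{theorem}

\begin{prop}[Factorisation, \cite{DKZ} and {\cite[Chs.~5 and 7]{DZ}}]\label{prop:fact}
Let $S$ be a $C_0$-semigroup on a Hilbert space and let $\|g\|\le b$ for a constant $b$. Then $S\diamond g$ has a continuous version. For $[r,r+h]\subset[0,1]$, the corresponding versions satisfy
\[
\E\Big[\sup_{r\le t\le r+h}\Big\|\int_r^tS(t-s)g_s\diff W_s\Big\|^4\Big]\;\le\;C\,b^4h^2,
\]
where $C$ depends only on $M$.
\end{prop}

\begin{prop}[Gaussian tails, cf.~\cite{Pin}]\label{prop:tail}
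Let $f$ be an integrand for a Hilbert space, and let $\sigma\le\sigma'\le1$ be stopping times with $\int_\sigma^{\sigma'}\|f_s\|^2\diff s\le v$ for a constant $v>0$. Then $Y:=\int_\sigma^{\sigma'}f_s\diff W_s$ satisfies $\Pro(\|Y\|\ge r\mid\mathcal F_\sigma)\le2e^{-r^2/(2v)}$ for $r>0$. Consequently,
\[
\E\big[e^{\|Y\|^2/(4v)}\mid\mathcal F_\sigma\big]\le3\qquad\text{and}\qquad\E\big[\|Y\|^4\mid\mathcal F_\sigma\big]\le16v^2 .
\]
\end{prop}

For this conditional form, note that the Hessian of $x\mapsto\cosh(\lambda\|x\|)$ has norm at most $\lambda^2\cosh(\lambda\|x\|)$. It\^o's formula thus gives $\E[\cosh(\lambda\|Y\|)\mid\mathcal F_\sigma]\le e^{\lambda^2v/2}$. Markov's inequality with $\lambda=r/v$ yields the tail bound, and the two moment bounds follow by integration.

\begin{thebibliography}{99}\small
\setlength{\itemsep}{1pt}
\bibitem{Bab} K.~I. Babenko. On conjugate functions. \emph{Dokl. Akad. Nauk SSSR} 62 (1948).
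\bibitem{BC} J.-B. Baillon and Ph. Cl\'ement. Examples of unbounded imaginary powers of operators. \emph{J. Funct. Anal.} 100 (1991).
\bibitem{BP} Z. Brze\'zniak and S. Peszat. Maximal inequalities and exponential estimates for stochastic convolutions in Banach spaces. \emph{CMS Conf. Proc.} 28 (2000).
\bibitem{BPZ} Z. Brze\'zniak, S. Peszat and J. Zabczyk. Continuity of stochastic convolutions. \emph{Czechoslovak Math. J.} 51 (2001).
\bibitem{Bur} D.~L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973).
\bibitem{CvW} S. Cox and J. van Winden. Sharp supremum and H\"older bounds for stochastic integrals indexed by a parameter. arXiv preprint (2024).
\bibitem{DKZ} G. Da Prato, S. Kwapie\'n and J. Zabczyk. Regularity of solutions of linear stochastic equations in Hilbert spaces. \emph{Stochastics} 23 (1987).
\bibitem{DZ} G. Da Prato and J. Zabczyk. \emph{Stochastic Equations in Infinite Dimensions}. 2nd ed., Cambridge University Press, 2014.
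\bibitem{GG} V.~I. Gurari\u{\i} and N.~I. Gurari\u{\i}. Bases in uniformly convex and uniformly smooth Banach spaces. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 35 (1971).
\bibitem{HS} E. Hausenblas and J. Seidler. A note on maximal inequality for stochastic convolutions. \emph{Czechoslovak Math. J.} 51 (2001).
\bibitem{Ich} A. Ichikawa. Some inequalities for martingales and stochastic convolutions. \emph{Stochastic Anal. Appl.} 4 (1986).
\bibitem{IMMTZ} I. Iscoe, M.~B. Marcus, D. McDonald, M. Talagrand and J. Zinn. Continuity of $l^2$-valued Ornstein--Uhlenbeck processes. \emph{Ann. Probab.} 18 (1990).
\bibitem{Jam} R.~C. James. Super-reflexive spaces with bases. \emph{Pacific J. Math.} 41 (1972).
\bibitem{Kot} P. Kotelenez. A submartingale type inequality with applications to stochastic evolution equations. \emph{Stochastics} 8 (1982).
\bibitem{Mor} F. M\'oricz. Moment inequalities and the strong laws of large numbers. \emph{Z. Wahrsch. Verw. Gebiete} 35 (1976).
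\bibitem{NV20} J. van Neerven and M. Veraar. Maximal estimates for stochastic convolutions in 2-smooth Banach spaces and applications to stochastic evolution equations. \emph{Philos. Trans. Roy. Soc. A} 378 (2020).
\bibitem{NV22} J. van Neerven and M. Veraar. Maximal inequalities for stochastic convolutions and pathwise uniform convergence of time discretisation schemes. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 10 (2022).
\bibitem{NZ} J. van Neerven and J. Zhu. A maximal inequality for stochastic convolutions in 2-smooth Banach spaces. \emph{Electron. Commun. Probab.} 16 (2011).
\bibitem{PZ} S. Peszat and J. Zabczyk. \emph{Stochastic Partial Differential Equations with L\'evy Noise}. Cambridge University Press, 2007.
\bibitem{Pin} I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} 22 (1994).
\bibitem{Pis} G. Pisier. Martingales with values in uniformly convex spaces. \emph{Israel J. Math.} 20 (1975).
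\bibitem{RZ} D. Russo and J. Zou. Controlling bias in adaptive data analysis using information theory. \emph{Proc. AISTATS} (2016).
\bibitem{SW} A. S\o jmark and F. Wunderlich. Functional weak convergence of stochastic integrals for moving averages and continuous-time random walks. arXiv preprint (2024).
\bibitem{Tub} L. Tubaro. An estimate of Burkholder type for stochastic processes defined by the stochastic integral. \emph{Stochastic Anal. Appl.} 2 (1984).
\bibitem{VW} M. Veraar and L. Weis. A note on maximal estimates for stochastic convolutions. \emph{Czechoslovak Math. J.} 61 (2011).
\end{thebibliography}

\end{document}
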